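# Wave propagation and the Stokes echo for compressible Navier–Stokes flow outside an obstacle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalized Huygens principle for the barotropic compressible Navier–Stokes equations outside an arbitrary smooth obstacle in $\mathbb R^3$, with the no-slip condition and small localized $H^3$ data. Besides the diffusion wave and the Huygens wave of the Cauchy problem, the solution contains a third wave, which fills the sound cone. It is radiated by the slowly decaying drag on the obstacle, and we call it the Stokes echo. We determine the leading term of all three waves. Unless the limiting momentum vanishes, the density perturbation has exact order $t^{-3/2}$ near the obstacle and $t^{-7/2}$ along almost every ray inside the cone. In that case the whole-space decay rate of the density in $L^p$ survives if and only if $p\le5$.

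## 1. Introduction

### 1.1 Background and motivation

Let $\Omega\subset\mathbb R^3$ be a connected exterior domain with nonempty, compact, smooth boundary. A viscous barotropic gas in $\Omega$ is governed by

$$
\begin{cases}
\rho_t+\operatorname{div}(\rho u)=0,\\
(\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla P(\rho)=Lu,\qquad L=\mu\Delta+(\mu+\mu')\nabla\operatorname{div},\\
u|_{\partial\Omega}=0,\qquad(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{cases}\tag{1.1}
$$

Here $\mu>0$, $2\mu+3\mu'\ge0$, and $P$ is smooth. We put $\nu=2\mu+\mu'$ and choose units in which the state at infinity is $(1,0)$ and $P'(1)=1$.

In the whole space, Hoff and Zumbrun [7, 8] showed that a small perturbation splits into a diffusing solenoidal part and a sound front of width $\sqrt t$. The density perturbation is of order $t^{-2+5/(2p)}$ in $L^p$. Liu and Wang [16] and Liu and Noh [15] proved the *generalized Huygens principle*, which bounds the nonlinear solution by

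$$
(1+t)^{-\frac32}\Big(1+\frac{|x|^2}{1+t}\Big)^{-\frac32}+(1+t)^{-2}\Big(1+\frac{(|x|-t)^2}{1+t}\Big)^{-\frac32}.\tag{1.2}
$$

Wave patterns have also been studied for flat boundaries and in one dimension [4, 9, 14], where solution formulas are available.

In exterior domains, Matsumura and Nishida [17] constructed global small solutions, and Deckelnick [3] obtained decay rates. Kobayashi [10] proved local energy decay for the linearized system. Kobayashi and Shibata [13] and Kobayashi [11, 12] derived $L^p$ estimates, $1\le p\le\infty$, for the nonlinear problem. The regularity assumptions were lowered in [18, 19]. These works estimate norms of the solution. To our knowledge, a space-time bound such as (1.2) has not been proved for any obstacle. There are three difficulties.

- Green's function of $\Omega$ is not explicit.
- Momentum is not conserved. The obstacle acts as a source that is not a divergence, whereas the proof of (1.2) moves a derivative from the source to Green's function.
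- This source decays only like $t^{-3/2}$. Estimating its sound field in absolute value does not give (1.2).

### 1.2 Wave patterns and main results

We use the following existence theorem of Matsumura and Nishida [17]; see [11, 18] for the barotropic formulation. Suppose that $\|(\rho_0-1,u_0)\|_{H^3(\Omega)}$ is small and

$$
u_0=0,\qquad Lu_0=\nabla P(\rho_0)\qquad\text{on }\partial\Omega.\tag{1.3}
$$

Then (1.1) has a unique global solution, $(\rho-1,u)\in C([0,\infty);H^3)\cap C^1([0,\infty);H^2\times H^1)$, and

$$
\sup_{t\ge0}\|(\rho-1,u)(t)\|_{H^3}\le C\|(\rho_0-1,u_0)\|_{H^3}.\tag{1.4}
$$

Fix $N\ge5$. Throughout the paper,

$$
r=|x|,\quad\hat x=\frac xr,\quad T=1+t,\quad\ell=\sqrt T,\quad d=|t-r|,\quad\omega=\Big(1+\frac{(r-t)_+}{\ell}\Big)^{-N}.
$$

The Huygens wave, the diffusion wave and the echo are measured by

$$
\mathcal H=T^{-2}\Big(1+\frac d\ell\Big)^{-N},\qquad\mathcal D=\frac{\omega}{(\ell+r)^3},\qquad\mathcal E=\frac{T\,\omega}{(1+r)^2(\ell+d)^{5/2}}.
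$$

**Theorem 1.1.** *Assume (1.3), and let $\varepsilon=\|\langle x\rangle^{N+5}(\rho_0-1,u_0)\|_{H^3(\Omega)}$ be sufficiently small. Then for all $x\in\Omega$ and $t\ge0$,*

$$
|\rho-1|\le C\varepsilon(\mathcal H+\mathcal E),\qquad|u|\le C\varepsilon(\mathcal H+\mathcal D+\mathcal E).\tag{1.5}
$$

To describe the leading terms, let $\Gamma$ be the kernel of $e^{\mu t\Delta}$, and define

$$
\mathcal O(x,t)=\Gamma(x,t)I+\mu\nabla\nabla^{\top}\!\int_t^\infty\Gamma(x,s)\,ds,\qquad\theta(\tau)=\frac{e^{-\tau^2/(2\nu)}}{\sqrt{2\pi\nu}}.
$$

Thus $\mathcal O$ is the Oseen kernel, and $\mathcal O(0,t)=c_0t^{-3/2}I$ with $c_0=\frac23(4\pi\mu)^{-3/2}$.

For $v_\infty\in\mathbb R^3$, the Stokes flow past the obstacle is the solution of

$$
\mu\Delta v=\nabla q,\quad\operatorname{div}v=0,\quad v|_{\partial\Omega}=0,\quad(q,v)\to(0,v_\infty)\ \text{ as }r\to\infty.\tag{1.6}
$$

Its drag is $\mathbf F=\int_{\partial\Omega}(\mu\partial_{\mathbf n}v-q\mathbf n)\,dS$, where $\mathbf n$ points into $\Omega$. It is classical [5, Chapter V] that this solution exists, is unique, and satisfies

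$$
v-v_\infty=O(r^{-1}),\qquad q=-\frac{\mathbf F\cdot x}{4\pi r^3}+O(r^{-3}),\qquad\mathbf F\cdot v_\infty=\mu\|\nabla v\|_{L^2}^2.
$$

In particular, $\mathbf F\ne0$ and $q\not\equiv0$ when $v_\infty\ne0$. We write $(q^j,v^j)$ for the solution with $v_\infty=e_j$.

**Theorem 1.2.** *In the setting of Theorem 1.1, let $M=\int_\Omega(\rho_0-1)\,dx$. The limit $J=\lim_{t\to\infty}\int_\Omega\rho u\,dx$ exists, and*

$$
J_j=\int_\Omega\big(\rho_0u_0\cdot v^j-(\rho_0-1)q^j\big)\,dx+O(\varepsilon^2).\tag{1.7}
$$

*Let $(q,v)$ and $\mathbf F$ correspond to $v_\infty=c_0J$. The following hold as $t\to\infty$.*

*(i) (Huygens and diffusion waves.) Put*

$$
n^a=\frac{M+J\cdot\hat x}{4\pi t^2}\,\theta'\Big(\frac{t-r}{\sqrt t}\Big),\qquad\alpha_p=\min\Big\{2-\frac5{2p},\ \frac32-\frac3{2p}\Big\}.
$$

*Then*

$$
\|\rho-1-n^a\|_{L^p(\Omega)}=o(t^{-2+\frac5{2p}})\qquad(1\le p<5),
$$

$$
\|u-n^a\hat x-\mathbf 1_{r\le t}\,\mathcal OJ\|_{L^p(\Omega)}=o(t^{-\alpha_p})\qquad(1\le p<\infty).
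$$

*(ii) (Near field.) $t^{3/2}(\rho-1,u)\to(q,v)$ uniformly on bounded subsets of $\Omega$.*

*(iii) (Echo.) Uniformly for $\xi$ in compact subsets of $\{0<|\xi|<1\}$,*

$$
t^{7/2}\big(\rho(t\xi,t)-1\big)\longrightarrow\frac{\mathbf F\cdot\xi}{8\pi|\xi|^3}\,\frac{5|\xi|-2}{(1-|\xi|)^{5/2}}.\tag{1.8}
$$

**Corollary 1.3.** *If $J\ne0$, then for large $t$ we have $\|u\|_{L^p}\asymp t^{-\alpha_p}$ for $1\le p\le\infty$, and*

$$
\|\rho-1\|_{L^p}\asymp\begin{cases}t^{-2+\frac5{2p}},&1\le p\le5,\\ t^{-\frac32},&5\le p\le\infty.\end{cases}
$$

**Remark 1.1.** The sum $\mathcal H+\mathcal D+\mathcal E$ is bounded by a multiple of (1.2). So (1.2) holds outside every smooth obstacle, with no convexity or non-trapping assumption. Theorem 1.2 shows that none of the three waves can be dropped.

**Remark 1.2.** Upper bounds for the $L^p$ norms of the pair $(\rho-1,u)$ go back to [11–13]. Our contribution is the pointwise bound, the leading terms, and the exact rates for the density. In particular, the whole-space rate $\|\rho-1\|_{L^\infty}=O(t^{-2})$ fails for every obstacle.

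**Remark 1.3.** By (1.7), $J\ne0$ for $\rho_0=1$ and $u_0=\delta\phi$, whenever $\phi\in C_c^\infty(\Omega)$, $\int\phi\cdot v^j\ne0$ for some $j$, and $\delta\neq0$ is small.

**Remark 1.4.** The velocity $c_0Jt^{-3/2}$ is the long-time tail of Alder and Wainwright [1]. It exerts the force $\mathbf Ft^{-3/2}$ on the obstacle. Formula (1.8) is the dipole field $\operatorname{div}\big(\mathbf F\,(t-r)^{-3/2}/(4\pi r)\big)$ that Curle's acoustic analogy [2] associates with this force.

We now outline the proof. As in [13], cut-off functions reduce the problem to local decay near the obstacle and a Cauchy problem with a compactly supported source. We first close a coarse ansatz, in which the two spatial exponents $\frac32$ in (1.2) are lowered to $1$. Wu, Wang and Zhang [20] used this profile to accommodate non-divergence terms in a two-fluid model. As they do, we also estimate separately the component in whose row of Green's function the slowest wave is absent; here it is the density.

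The loss is then recovered. We show that the source equals $T^{-3/2}$ times a fixed function, up to $O(T^{-11/5})$. The main term can be integrated by parts in time against the Huygens wave, and this produces $\mathcal E$. Finally, an integration by parts transversal to the backward sound cone shows that the quadratic terms do not contribute to (1.8).

**Notation.** We write $B_{R'}=B_{R'}(0)$ and $\Omega_{R'}=\Omega\cap B_{R'}$, and fix $R$ with $\mathbb R^3\setminus\Omega\subset B_R$. Four-vectors are written $f=(f_n,f_m)\in\mathbb R\times\mathbb R^3$. We put $X^k=H^k\times(H^{k-1})^3$ and $\varphi(t)=(1+t)^{-3/2}$. The symbols $*$ and $\star$ denote convolution over $\mathbb R^3$ and over $\mathbb R^3\times[0,t]$. The letter $\gamma$ denotes a small positive constant.

## 2. Green's function

### 2.1 Linearization and reformulation

For $U=(n,m)=(\rho-1,\rho u)$, system (1.1) reads

$$
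U_t=\mathcal AU+\mathcal NQ,\qquad m|_{\partial\Omega}=0,\tag{2.1}
$$

where

$$
\mathcal AU=(-\operatorname{div}m,\ Lm-\nabla n),\qquad\mathcal NQ=(0,\ \operatorname{div}Q_1+LQ_2),
$$

$$
Q_1=-\rho u\otimes u-(P(\rho)-P(1)-n)I,\qquad Q_2=-nu.
$$

The pair $Q=(Q_1,Q_2)$ is a smooth function of $U$ that vanishes to second order at $0$.

Let $G(t)=e^{t\mathcal A}$ on $\mathbb R^3$. It is a contraction on every $H^k$. The Hodge decomposition gives $G=G^a+\operatorname{diag}(0,\mathcal O)$. Denote the Laplace transforms of $G$ and $G^a$ by $\mathcal R_0(\lambda)$ and $\mathcal R^a(\lambda)$. The symbol of $\mathcal R^a$ is

$$
\frac1{\lambda^2+(1+\nu\lambda)|\xi|^2}\begin{pmatrix}\lambda+\nu|\xi|^2&-i\xi^\top\\-i\xi&\lambda\,\xi\xi^\top/|\xi|^2\end{pmatrix}.\tag{2.2}
$$

Put $\beta=(1+\nu\lambda)^{-1/2}$, $\kappa=\lambda\beta$ and $w_\lambda=\beta^2e^{-\kappa r}/(4\pi r)$. Then $\mathcal R^a$ has the kernel

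$$
\begin{pmatrix}\beta^2(\nu\delta_0+\lambda w_\lambda)&-\nabla^\top w_\lambda\\[1mm]-\nabla w_\lambda&\dfrac1\lambda\nabla\nabla^\top\dfrac{e^{-\kappa r}-1}{4\pi r}\end{pmatrix},\tag{2.3}
$$

and the Laplace transform of $\mathcal O$ is

$$
\frac{e^{-r\sqrt{\lambda/\mu}}}{4\pi\mu r}I+\frac1\lambda\nabla\nabla^\top\frac{1-e^{-r\sqrt{\lambda/\mu}}}{4\pi r}.\tag{2.4}
$$

**Lemma 2.1.** *Let $B$ be a ball and $k\ge1$. As operators from $\{f\in X^k:\operatorname{supp}f\subset\bar B\}$ to $H^k(B)\times H^{k+1}(B)^3$, $\mathcal R^a$ extends holomorphically in $\lambda$, and $\mathcal R_0$ holomorphically in $\sqrt\lambda$, to a neighborhood of $0$.*

*Proof.* Expand the exponentials in (2.3) and (2.4) in power series. In the terms carrying $\lambda^{-1}$, the order zero cancels, and the order one is constant in $x$ and is annihilated by $\nabla\nabla^\top$. All remaining coefficients are holomorphic as claimed. Locally, convolution with $r^{j-1}$ gains two derivatives for $j\ge0$ and four for $j\ge2$, with norm at most $C^{j+1}$. Hence the series converge in the stated operator norm. ∎

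### 2.2 Local decay

**Lemma 2.2.** *Let $k\ge1$, and let $f$ and $Q$ be supported in a closed ball $B$ of radius $3$. Then for $t>0$,*

$$
\|G^a(t)f\|_{H^k(B)}\lesssim t^{-\frac12}e^{-\gamma t}\|f\|_{X^k},
$$

$$
\big\|[G(t)\mathcal NQ]_n-e^{-t/\nu}\operatorname{div}Q_2\big\|_{H^k(B)}\lesssim t^{-\frac12}e^{-\gamma t}\|Q\|_{H^k}.
$$

*Proof.* Since $-\Delta w_\lambda=\beta^2(\delta_0-\lambda^2w_\lambda)$, the function in the second estimate has the Laplace transform

$$
-w_\lambda*\operatorname{div}\operatorname{div}Q_1-\nu\beta^2\lambda^2\,w_\lambda*\operatorname{div}Q_2.
$$

By the expansion in Lemma 2.1, both localized transforms are holomorphic in a disc $|\lambda|<2\eta$.

Choose $\vartheta>\pi/2$ close to $\pi/2$. For $|\lambda|\ge\eta$ and $|\arg\lambda|\le\vartheta$, we have $|\kappa^2|\asymp|\lambda|$, and $\arg\kappa^2$ stays away from $\pm\pi$. The denominator in (2.2) equals $\beta^{-2}(\kappa^2+|\xi|^2)$, so its modulus is at least $c|\lambda|(|\lambda|+|\xi|^2)$. Both transforms are therefore $O(|\lambda|^{-1/2})$ in the stated norms.

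Now invert along the rays $\arg\lambda=\pm\vartheta$, $|\lambda|\ge\eta$, joined by a vertical segment in $\operatorname{Re}\lambda<0$. ∎

Let $\mathcal A_\Omega$ be the realization of $\mathcal A$ in $L^2(\Omega)^4$ with domain $\{m\in H^1_0,\ Lm-\nabla n\in L^2\}$. It is dissipative, and it is maximal by the Lax–Milgram argument below. The next result is a version of the local energy decay of [10, 13]. We prove it because we need the leading term and the $H^2$ norm.

**Proposition 2.3.** *Let $R'>R$ and $k\in\{1,2\}$. There is a bounded operator $\mathcal K$ from $\{f\in X^k(\Omega):f=0\text{ outside }B_{R'}\}$ to $H^k(\Omega_{R'})^4$ such that*

$$
\|e^{t\mathcal A_\Omega}f-\varphi(t)\mathcal Kf\|_{H^k(\Omega_{R'})}\lesssim t^{-\frac34}(1+t)^{-\frac74}\|f\|_{X^k},\qquad t>0.
$$

*Proof.* The equation $(\lambda-\mathcal A_\Omega)(n,m)=f$ is equivalent to

$$
n=\frac{f_n-\operatorname{div}m}\lambda,\qquad P_\lambda m:=\lambda m-Lm-\frac{\nabla\operatorname{div}m}\lambda=f_m-\frac{\nabla f_n}\lambda,\qquad m\in H^1_0.
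$$

Let $\mathcal R_\Omega(\lambda)f$ be the restriction of the solution to $\Omega_{R'}$.

***Middle frequency part.*** Let $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$. Then

$$
\operatorname{Re}\langle P_\lambda m,m\rangle\ge\mu\|\nabla m\|_2^2,\qquad|\lambda|\|m\|_2^2\le|\langle P_\lambda m,m\rangle|+C_\lambda\|\nabla m\|_2^2.
$$

Hence $P_\lambda:H^1_0\to H^{-1}$ is invertible. By regularity for strongly elliptic Dirichlet problems, so is $P_\lambda:H^{k+1}\cap H^1_0\to H^{k-1}$. Thus $\mathcal R_\Omega$ is holomorphic near every such $\lambda$.

***High frequency part.*** For $|\lambda|\ge1$ and $|\arg\lambda|\le3\pi/4$, the Dirichlet resolvent $m=(\lambda-L)^{-1}h$ satisfies

$$
\|m\|_{H^k}\lesssim|\lambda|^{-\frac14}\|h\|_{H^{k-1}},\qquad\|m\|_{H^{k+1}}\lesssim|\lambda|^{\frac12}\|h\|_{H^{k-1}}.\tag{2.5}
$$

Indeed, the spectral theorem and elliptic regularity give $|\lambda|^{1/2}\|m\|_{H^1}+\|m\|_{H^2}\lesssim\|h\|_2$ and $\|m\|_{H^3}\lesssim|\lambda|\|m\|_{H^1}+\|h\|_{H^1}$. For $h\in H^1_0$ they also give $\|m\|_{H^2}\lesssim|\lambda|^{-1/2}\|h\|_{H^1}$. A general $h\in H^1$ is cut off at distance $|\lambda|^{-1/2}$ from $\partial\Omega$. This gives $h=h'+h''$ with $h''\in H^1_0$ and, by the trace inequality,

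$$
\|h'\|_2\lesssim|\lambda|^{-1/4}\|h\|_{H^1},\qquad\|h''\|_{H^1}\lesssim|\lambda|^{1/4}\|h\|_{H^1}.
$$

This proves (2.5).

Consequently $\lambda^{-1}\nabla\operatorname{div}(\lambda-L)^{-1}$ has norm $O(|\lambda|^{-1/2})$ on $H^{k-1}$. For large $|\lambda|$, a Neumann series inverts $P_\lambda$, and $\|\mathcal R_\Omega(\lambda)\|_{X^k\to H^k}\lesssim|\lambda|^{-1/4}$.

***Low frequency part.*** For $\phi\in H^{k+1/2}(\partial\Omega)^3$, the exterior Stokes problem $\mathcal A(n,m)=0$, $m|_{\partial\Omega}=\phi$, has a unique solution with $n,\nabla m\in L^2$ and $m\in L^6$. Near the boundary this solution belongs to $H^k\times H^{k+1}$, and it depends continuously on $\phi$ [5, Chapters IV–V]. Extend it into the obstacle by a bounded extension operator. Call the result $U_\phi$, and set $\mathcal B\phi=-\mathcal AU_\phi$.

Then $\mathcal B\phi\in X^k(\mathbb R^3)$ vanishes in $\Omega$. Moreover $\mathcal R_0(0)\mathcal B\phi=U_\phi$, because the difference is an entire Stokes solution in $L^2\times L^6$.

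Let $\operatorname{tr}$ denote the trace of the $m$-component on $\partial\Omega$. By Lemma 2.1, $\Theta(\lambda)=\operatorname{tr}\mathcal R_0(\lambda)\mathcal B$ is holomorphic in $\sqrt\lambda$, and $\Theta(0)=I$. Let $f^e$ be an extension of $f$ to $\mathbb R^3$. For small $\lambda$ with $\operatorname{Re}\lambda>0$, the function

$$
\mathcal R_0(\lambda)\big(f^e-\mathcal B\,\Theta(\lambda)^{-1}\operatorname{tr}\mathcal R_0(\lambda)f^e\big)
$$

lies in $H^k\times H^{k+1}$, solves the resolvent equation in $\Omega$, and has zero trace. By uniqueness, its restriction is $\mathcal R_\Omega(\lambda)f$. So $\mathcal R_\Omega$ is holomorphic in $\sqrt\lambda$ near $0$.

The three parts show that $\mathcal R_\Omega$ extends holomorphically to a sector $|\arg\lambda|\le\vartheta$ with $\vartheta>\pi/2$. In this sector,

$$
\|\mathcal R_\Omega(\lambda)\|\lesssim(1+|\lambda|)^{-\frac14},\qquad\mathcal R_\Omega(\lambda)=\mathcal R^{(0)}+\sqrt\lambda\,\mathcal R^{(1)}+\lambda\mathcal R^{(2)}+O(|\lambda|^{\frac32}).
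$$

By uniqueness of Laplace transforms, the restricted semigroup is $\frac1{2\pi i}\int e^{\lambda t}\mathcal R_\Omega(\lambda)\,d\lambda$ along the boundary of the sector. The first bound shows that this integral is $O(t^{-3/4})$. In the expansion, the polynomial terms integrate to zero. What remains is $t^{-3/2}\mathcal K+O(t^{-5/2})$, with $\mathcal K=-\mathcal R^{(1)}/(2\sqrt\pi)$. ∎

## 3. Pointwise behavior of Green's function

For $r\ge1$, put $\mathsf e(x,t)=\exp(-\gamma|t-r|/\sqrt r)$. Considering separately $r<T/2$, $T/2\le r\le2T$ and $r>2T$, one finds

$$
r^{-p}\,\mathsf e\lesssim T^{-p}(1+d/\ell)^{-N'}\qquad\text{for all }p,N',\gamma>0.\tag{3.1}
$$

The Oseen kernel is smooth, even and self-similar. With $\Pi=\nabla\nabla^\top(4\pi r)^{-1}$, we have $\mathcal O-\Pi=\Gamma I-\mu\nabla\nabla^\top\int_0^t\Gamma\,ds$. Therefore

$$
|\partial^\alpha\mathcal O|\lesssim(\sqrt t+r)^{-3-|\alpha|},\quad|\nabla\mathcal O|\lesssim\frac r{(\sqrt t+r)^5},\quad|\partial^\alpha(\mathcal O-\Pi)|\lesssim r^{-3-|\alpha|}e^{-\frac{r^2}{Ct}}.\tag{3.2}
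$$

**Lemma 3.1.** *Let $a(\lambda)$ be a polynomial in $\beta$, and let $h(r,t)$ be the inverse Laplace transform of $a(\lambda)e^{-\kappa r}$, where $r\ge1$. Then $h$ is smooth, $h=0$ for $t\le0$, $\int h\,dt=a(0)$, and*

$$
|\partial_t^i\partial_r^j(\partial_t+\partial_r)^lh|\lesssim r^{-\frac{1+i+j}2-l}\,\mathsf e.\tag{3.3}
$$

*Moreover, $r\,\partial_th-a(0)\,\theta'\big((t-r)/\sqrt r\big)\to0$ as $r\to\infty$, uniformly in $t$.*

*Proof.* Near $0$ we have $\kappa-\lambda=-\frac\nu2\lambda^2+O(|\lambda|^3)$. On the imaginary axis, $\operatorname{Re}\kappa>0$ for $\lambda\ne0$. At infinity, $\kappa\sim\sqrt{\lambda/\nu}$. Hence for $\lambda=\sigma+i\eta$ with $|\sigma|\le\gamma$,

$$
\operatorname{Re}(\kappa-\lambda)\ge c\min\{\eta^2,|\eta|^{1/2}\}-C\sigma^2.
$$

Move the inversion contour to $\sigma=-\gamma\operatorname{sign}(t-r)/\sqrt r$. On this line,

$$
|e^{\lambda t-\kappa r}|\lesssim\mathsf e\cdot\exp\big(-cr\min\{\eta^2,|\eta|^{1/2}\}\big).
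$$

Each $\partial_t$ or $\partial_r$ produces a factor $O(|\lambda|)$, and $\partial_t+\partial_r$ produces $\lambda-\kappa=O(|\lambda|^2)$. Integration in $\eta$ gives (3.3).

For $t\le0$, the contour can be moved to $\sigma=+\infty$, so $h=0$. The value of $\int h\,dt$ follows from Fourier inversion. For the last claim, substitute $\lambda=i\eta/\sqrt r$ and use dominated convergence. ∎

Let $h_0,h_1,h_2$ be the functions of Lemma 3.1 that correspond to $a_0=1$ and

$$
a_1=\begin{pmatrix}\beta^4&\beta^3\hat x^\top\\\beta^3\hat x&\beta^2\hat x\hat x^\top\end{pmatrix},\qquad a_2=\begin{pmatrix}0&\beta^2\hat x^\top\\\beta^2\hat x&\beta(3\hat x\hat x^\top-I)\end{pmatrix}.
$$

**Proposition 3.2 (Space-time description of Green's function).** *For $r\ge1$ and $t>0$,*

$$
G=G^\flat+\operatorname{diag}(0,\Xi),\qquad G^\flat=\frac{\partial_th_1}{4\pi r}+\frac{h_2}{4\pi r^2},\qquad\Xi=\mathcal O-\Pi\int_t^\infty h_0\,ds.
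$$

*These kernels satisfy*

$$
|\partial_x^\alpha G^\flat|\lesssim r^{-2-\frac{|\alpha|}2}\mathsf e,\qquad|\partial_x^\alpha\Xi-\mathbf 1_{r\le t}\,\partial_x^\alpha\mathcal O|\lesssim r^{-3-\frac{|\alpha|}2}\mathsf e,\tag{3.4}
$$

$$
|(\nabla+\hat x\,\partial_t)G^\flat|\lesssim r^{-3}\mathsf e.\tag{3.5}
$$

*As $r\to\infty$, uniformly in $t$,*

$$
4\pi r^2G=\theta'\Big(\frac{t-r}{\sqrt r}\Big)\binom1{\hat x}\binom1{\hat x}^{\!\top}+o(1).\tag{3.6}
$$

*Proof.* Carrying out the differentiations in (2.3) gives

$$
\Big(\frac{\lambda a_1}{4\pi r}+\frac{a_2}{4\pi r^2}\Big)e^{-\kappa r}+\frac{e^{-\kappa r}-1}\lambda\operatorname{diag}(0,\Pi).
$$

Inversion yields the formula for $G$. The estimates follow from Lemma 3.1 and (3.2), where for $r>t$ we write $\Xi=(\mathcal O-\Pi)+\Pi\int_0^th_0\,ds$. ∎

The derivatives of $G$ are thus controlled by

$$
K_1=T^{-\frac52}(1+d/\ell)^{-N-5},\qquad K_2=(1+r)(\ell+r)^{-5}\omega,
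$$

and $K_2$ is not needed in the density row.

**Lemma 3.3.** *Let $x\in\mathbb R^3$, $B=B_1(x)$, $B'=B_3(x)$ and $1\le k\le3$. Put $I_j=(K_j(t)*|Q|)(x)$. Then*

$$
\|G(t)\mathcal NQ\|_{H^k(B)}\lesssim t^{-\frac12}e^{-\gamma t}\|Q\|_{H^{k+1}(B')}+I_1+I_2,\tag{3.7}
$$

$$
|G(t)\mathcal NQ(x)|\lesssim t^{-\frac12}e^{-\gamma t}\|Q\|_{H^2(B')}^{\frac12}\|Q\|_{H^3(B')}^{\frac12}+I_1+I_2,\tag{3.8}
$$

$$
\big\|[G(t)\mathcal NQ]_n-e^{-t/\nu}\operatorname{div}Q_2\big\|_{H^k(B)}\lesssim t^{-\frac12}e^{-\gamma t}\|Q\|_{H^k(B')}+I_1.\tag{3.9}
$$

*Proof.* Let $\zeta_x\in C_c^\infty(B')$ equal $1$ on $B_2(x)$. For the far piece $(1-\zeta_x)Q$, put all derivatives on $G$ and use (3.1), (3.2) and (3.4).

For the near piece $\zeta_xQ$, the acoustic part is covered by Lemma 2.2. The Oseen part does not enter (3.9). It is bounded by heat smoothing when $t\le1$, and by $CI_2$ when $t\ge1$. To obtain (3.8), apply Agmon's inequality $\|\cdot\|_\infty\lesssim\|\cdot\|_{H^1}^{1/2}\|\cdot\|_{H^2}^{1/2}$ to the terms estimated in Sobolev norms. ∎

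## 4. Pointwise estimates for the nonlinear system

The coarse weight is

$$
\Phi=\Big(\frac1{\ell(\ell+r)^2}+\frac1{\ell^2(\ell+(t-r)_+)^2}\Big)\omega.
$$

For $r\ge t$ we have $\mathcal D+\mathcal E\lesssim\mathcal H\asymp\Phi$. For $r\le t$ we have $\mathcal E\asymp T^{-3/2}(1+r)^{-2}+T^{-1}(\ell+d)^{-5/2}$, and the first summand is $O(\mathcal D)$. It follows that

$$
\mathcal H+\mathcal D+\mathcal E\lesssim\Phi\lesssim T^{-\frac32},\qquad\Phi^{\frac32}\lesssim\mathcal H+\mathcal D+\mathcal E,\qquad\Phi^2\lesssim T^{-\frac12}(\mathcal H+\mathcal E).\tag{4.1}
$$

On bounded sets, $\Phi\asymp\mathcal E\asymp T^{-3/2}$. Each of our weights $W$ is temperate:

$$
W(y,s)\lesssim(1+|x-y|+|t-s|)^C\,W(x,t).\tag{4.2}
$$

So bounds by these weights are preserved under bounded translations and under convolution in time with $t^{-1/2}e^{-\gamma t}$.

Choose smooth cut-offs $\chi$ and $\tilde\chi$ as follows: $\chi=0$ on $B_R$ and $\chi=1$ outside $B_{R+1}$; $\tilde\chi=0$ on $B_{R+1}$ and $\tilde\chi=1$ outside $B_{R+2}$. Duhamel's principle in $\mathbb R^3$ gives

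$$
\chi U=V^0+V^1+Z,\qquad V^0=G(t)(\chi U_0),\quad V^1=G\star\mathcal N(\chi Q),\quad Z=G\star g.\tag{4.3}
$$

Here $g=[\chi,\mathcal A]U+[\chi,\mathcal N]Q$. It is supported in $R\le r\le R+1$ and contains at most one derivative of $U$.

Since $g\in C([0,\infty);H^2)$, the function $V=V^0+V^1=\chi U-Z$ lies in $C(H^2)\cap C^1(L^2)$. The difference $Y=U-\tilde\chi V$ solves

$$
Y_t=\mathcal A_\Omega Y+f,\qquad f=(1-\tilde\chi)\mathcal NQ-[\tilde\chi,\mathcal A]V,\qquad Y(0)=(1-\tilde\chi)U_0.\tag{4.4}
$$

Both $f$ and $Y(0)$ vanish outside $B_{R+2}$, and

$$
\|f\|_{X^k}\lesssim\|Q\|_{H^{k+1}(\Omega_{R+2})}+\|V\|_{H^k(B_{R+2})}.\tag{4.5}
$$

**Initial propagation.** Split $\chi U_0$ with $\zeta_x$ as in Lemma 3.3. For the near piece, use contractivity when $t\le1$, and Lemma 2.2 and (3.2) when $t\ge1$. For the far piece, use (3.4). Translation by $y$ changes $\mathcal H$ and $\mathcal D$ by a factor at most $C\langle y\rangle^{N+3}$, and $\int\langle y\rangle^{N+3}|U_0|\,dy\lesssim\varepsilon$. Hence

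$$
\|V^0\|_{H^3(B_1(x))}\lesssim\varepsilon(\mathcal H+\mathcal D),\qquad\|V^0_n\|_{H^3(B_1(x))}\lesssim\varepsilon\mathcal H.\tag{4.6}
$$

If $t\ge4$ and $r\le t/2$, the same argument bounds the contribution of $G^a$ by $C\varepsilon T^{-3}$. Applying the mean value theorem and (3.2) to $\mathcal O$, we get

$$
\Big\|V^0-\Big(0,\ \mathcal O(\cdot,t)\int\chi m_0\Big)\Big\|_{H^2(B_1(x))}\lesssim\varepsilon(1+r)T^{-\frac52}.\tag{4.7}
$$

**Nonlinear coupling.** Define

$$
\Lambda(t)=\sup_{0\le s\le t}\ \sup_{x\in\mathbb R^3}\ \frac{\|U(s)\|_{H^2(\Omega\cap B_1(x))}}{\Phi(x,s)}.
$$

We first check that $\Lambda$ is finite and continuous. On an interval $[0,t_1]$, the kernels of Section 3 decay faster than any power of $r$, since $N$ is arbitrary there. By (1.4) and Moser's inequality, local $H^3$ norms of $Q$ are bounded by local $H^2$ norms of $U$. For $\delta>0$, let

$$
\Lambda_\delta(t)=\sup_x\frac{\|U(t)\|_{H^2(\Omega\cap B_1(x))}}{\langle x\rangle^{-N-1}+\delta},
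$$

which is finite. Use (1.4) near the obstacle, and (4.3) and (3.7) elsewhere. This gives

$$
\Lambda_\delta(t)\le C(t_1)\Big(1+\int_0^t(t-s)^{-1/2}\Lambda_\delta(s)\,ds\Big)
$$

uniformly in $\delta$. By Gronwall's lemma, the local $H^2$ norms of $U$ are $O(\langle x\rangle^{-N-1})$ on $[0,t_1]$. Since $\Phi\asymp\langle x\rangle^{-N}$ there and $U\in C(H^2)$, the claim follows.

Next we estimate $\Lambda$. The algebra property of $H^2$, Moser's inequality and (1.4) give

$$
|\chi Q|+\|\chi Q\|_{H^2(B_3(x))}\lesssim\Lambda^2\Phi^2,\qquad\|\chi Q\|_{H^3(B_3(x))}\lesssim\varepsilon\Lambda\Phi.\tag{4.8}
$$

The same bounds hold for $Q$ on each $\Omega_{R'}$, with $T^{-3/2}$ in place of $\Phi$. Put $\Lambda_*=\varepsilon+\varepsilon\Lambda+\Lambda^2$. We have $\Phi^2\lesssim S\omega$, where $S$ is the source in Lemma 6.1. That lemma, (3.7) and (4.6) yield

$$
\|V\|_{H^2(B_1(x))}\lesssim\Lambda_*\Phi.
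$$

By (4.5), $\|f\|_{X^2}\lesssim\Lambda_*T^{-3/2}$. Apply Proposition 2.3 with $k=2$ to (4.4) when $t\ge1$, and use (1.4) when $t\le1$. We obtain

$$
\|U\|_{H^2(\Omega_{R+4})}+\|g\|_{L^1}\lesssim\Lambda_*T^{-\frac32}.\tag{4.9}
$$

For $r\ge R+3$, the ball $B_1(x)$ has distance at least $1$ from $\operatorname{supp}g$. Also, $r^{-3/2}d^{-3/2}\lesssim\Phi$ when $1\le r\le t-\ell$. So (3.4) and Lemma 6.2(a), (b) give $\|Z\|_{H^2(B_1(x))}\lesssim\Lambda_*\Phi$.

Altogether $\Lambda\le C(\varepsilon+\varepsilon\Lambda+\Lambda^2)$. Since $\Lambda(0)\lesssim\varepsilon$, continuity implies

$$
\Lambda(t)\lesssim\varepsilon\qquad\text{for all }t\ge0.\tag{4.10}
$$

Now (3.8), (4.8), (4.1) and Lemma 6.1 give the two bounds

$$
|V^1|\lesssim\varepsilon^2(\mathcal H+\mathcal D+\mathcal E),\qquad|V^1|\lesssim\varepsilon^2\big(T^{-\frac94}+\ell^{-\frac12}\mathcal D\big).\tag{4.11}
$$

**Expansion near the obstacle.** Fix $R'>R+2$. By (3.7) with $k=1$, (4.8) and Lemma 6.1, we have $\|V^1\|_{H^1(B_{R'})}\lesssim\varepsilon^2T^{-11/5}$. Together with (4.7), this gives

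$$
V=\varphi(t)\Big(0,\ c_0\int\chi m_0\Big)+O(\varepsilon T^{-\frac{11}5})\quad\text{in }H^1(B_{R'}).
$$

Hence $f=\varphi(t)f_\infty+O(\varepsilon T^{-11/5})$ in $X^1$, with $\|f_\infty\|_{X^1}\lesssim\varepsilon$.

Expansions of this form are stable under convolution in time. First,

$$
\int_0^t\varphi(t-s)\varphi(s)\,ds=\frac{4t}{(2+t)^2\sqrt{1+t}}=4\varphi(t)+O(T^{-\frac52}).
$$

Second, if $\psi$ is integrable and $\psi(s)=O(s^{-11/5})$ at infinity, then splitting at $s=t/2$ gives

$$
\int_0^t\varphi(t-s)\psi(s)\,ds=\varphi(t)\int_0^\infty\psi\,ds+O(T^{-\frac{11}5}).
$$

Third, the convolution of the two remainders is $O(T^{-11/5})$.

Apply these facts to (4.4), using Proposition 2.3 with $k=1$. We find a function $U_\infty$, of size $O(\varepsilon)$ in each $H^1(\Omega_{R'})$, such that

$$
\|U-\varphi U_\infty\|_{H^1(\Omega_{R'})}+\|g-\varphi g_\infty\|_{L^1}\lesssim\varepsilon T^{-\frac{11}5},\qquad g_\infty=[\chi,\mathcal A]U_\infty.\tag{4.12}
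$$

**The echo.** For $1\le r\le t-\ell$,

$$
\mathcal E\asymp r^{-1}d^{-\frac52}+r^{-2}d^{-\frac32}\ge r^{-\frac32}d^{-2}.
$$

We apply Lemma 6.2 to the pieces of $Z$ and of its derivatives, for $r\ge R+3$.

- The piece $G^\flat\star(\varphi g_\infty)$ is $O(\varepsilon(\mathcal H+\mathcal E))$. This follows from part (c) behind the front and from part (a) elsewhere.
- The piece $G^\flat\star(g-\varphi g_\infty)$ is $O(\varepsilon(\mathcal H+(\ell+d)^{-1/5}\mathcal E))$, by part (a) with $p=11/5$.
- The derivatives of $G^\flat$, and the non-Oseen part of $\Xi$ and its derivatives, carry an extra factor $r^{-1/2}$ in (3.4). By part (a), they contribute $O(\varepsilon(\mathcal H+\mathcal E))$.
- The Oseen part contributes $O(\varepsilon\mathcal D)$ by part (b), and only to the momentum.

Thus, for $r\ge R+3$,

$$
\|Z\|_{H^3(B_1(x))}\lesssim\varepsilon(\mathcal H+\mathcal D+\mathcal E),\qquad\|Z_n\|_{H^3(B_1(x))}\lesssim\varepsilon(\mathcal H+\mathcal E).\tag{4.13}
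$$

Estimates (4.6), (4.9), (4.11) and (4.13) prove the bound for $u=m/\rho$ in (1.5).

**The density.** Estimate (3.8) loses too much for the density. We isolate the term responsible and treat it by a damped transport equation, in the spirit of Hoff's effective flux [6]. Put

$$
n^s=\int_0^te^{-(t-s)/\nu}\operatorname{div}(\chi Q_2)(s)\,ds,\qquad n^r=n-n^s.
$$

For $r\ge R+3$, combine (3.9) for $k=2,3$ with (4.1), (4.6), (4.8), (4.13) and Lemma 6.1. The result is

$$
\|n^r\|_{H^2(B_1(x))}\lesssim\varepsilon(\mathcal H+\mathcal E),\qquad\|n^r\|_{H^3(B_1(x))}\lesssim\varepsilon\Phi.\tag{4.14}
$$

The function $n^s$ belongs to $C^1([0,\infty);H^2)$, and in this region it is locally bounded in $H^3$. So it is of class $C^1$ there. Since $Q_2=-(n^s+n^r)u$, it satisfies

$$
n^s_t+u\cdot\nabla n^s+\Big(\frac1\nu+\operatorname{div}u\Big)n^s=-\operatorname{div}(n^ru).
$$

Agmon's inequality, (1.4) and (4.10) give $|\nabla u|\lesssim\varepsilon\Phi^{1/2}$. By (4.14) and (4.1),

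$$
|\operatorname{div}(n^ru)|\lesssim\varepsilon^2\big(\Phi^2+\Phi^{\frac12}(\mathcal H+\mathcal E)\big)\lesssim\varepsilon^2T^{-\frac12}(\mathcal H+\mathcal E).
$$

At $t=0$ we have $n^s=0$. On $r=R+3$, (4.8) and Agmon's inequality give $|n^s|\lesssim\varepsilon^2T^{-9/4}$.

Follow the particle path backward from $(x,t)$ until it reaches time $0$ or this sphere. For small $\varepsilon$ we have $|u|\le1$ and $|\operatorname{div}u|\le1/(2\nu)$. Integration along the path and (4.2) give

$$
|n^s|\lesssim\varepsilon^2T^{-\frac12}(\mathcal H+\mathcal E),\qquad r\ge R+3.\tag{4.15}
$$

Together with (4.14) and (4.9), this proves Theorem 1.1. ∎

## 5. Asymptotic profiles

### 5.1 The limiting momentum

By (4.10), $U(t)\in W^{2,1}(\Omega)$. Integrating the equation for $\chi U$ gives $\int\chi U(t)=\int\chi U_0+\int_0^t\!\int g$. By (4.9), $g$ is integrable in space-time and $\int_\Omega(1-\chi)U\to0$. Mass is conserved. Hence $J$ exists, and

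$$
(M,J)=\int\chi U_0\,dy+\int_0^\infty\!\!\int g\,dy\,ds.\tag{5.1}
$$

Test (2.1) with $(-q^j,v^j)$. Using $\operatorname{div}v^j=0$ and $Lv^j=\nabla q^j$, we get

$$
\frac d{dt}\int_\Omega(m\cdot v^j-nq^j)\,dx=\int_\Omega\big(\rho u\otimes u:\nabla v^j-nu\cdot\nabla q^j\big)\,dx=O(\varepsilon^2T^{-\frac32}).
$$

Here $v^j-e_j\in L^4$ and $q^j\in L^2$, while $\|m\|_{L^{4/3}}+\|n\|_{L^2}\to0$ by (1.5). So the integral on the left tends to $J_j$. This proves (1.7).

### 5.2 The front, the core and the near field

**Lemma 5.1.** *Fix $A\ge1$. As $t\to\infty$,*

$$
U=n^a\,(1,\hat x)+o(t^{-2})\quad\text{uniformly for }d\le A\ell,\tag{5.2}
$$

$$
|U-(0,\mathcal OJ)|\le t^{-\frac32}\Big(\frac Cr+o(1)\Big)\quad\text{uniformly for }R+3\le r\le A\ell,\tag{5.3}
$$

*where $C$ does not depend on $A$.*

*Proof.* By (4.11), $V^1$ is negligible in both zones.

In the first zone, the part of the data in $|y|\ge t/8$ contributes $o(t^{-2})$, by contractivity in $H^2$ and the weight on the data. For $|y|\le t/4$, we have $|G(x-y,\sigma)|\lesssim t^{-2}$ for all $\sigma>0$. For fixed $(y,s)$, (3.6) gives

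$$
4\pi t^2G(x-y,t-s)=\theta'\Big(\frac{t-r}{\sqrt t}\Big)\binom1{\hat x}\binom1{\hat x}^{\!\top}+o(1),
$$

uniformly in the zone. Dominated convergence and (5.1) prove (5.2).

In the second zone, $V^0$ is described by (4.7). The times $s\ge t/2$ contribute to $Z$ at most

$$
Ct^{-3/2}\sup_{|y|\le R+1}\int_0^\infty|G(x-y,\sigma)|\,d\sigma\lesssim t^{-3/2}r^{-1}.
$$

For $s\le t/2$ and $|y|\le R+1$, the difference $t^{3/2}\big(G(x-y,t-s)-\operatorname{diag}(0,\mathcal O(x,t))\big)$ is bounded. For fixed $(y,s)$, it tends to $0$ uniformly in the zone. Dominated convergence and (5.1) prove (5.3). ∎

*Proof of Theorem 1.2(i).* The profiles satisfy the bounds (1.5) for $t\ge1$, and $u-m=-nu$ is of lower order. Direct integration gives

$$
\|\mathcal H\|_{L^p(d\ge A\ell)}\lesssim A^{-1}T^{-2+\frac5{2p}},\qquad\|\mathcal D\|_{L^p(r\ge A\ell)}\lesssim(A\ell)^{-3+\frac3p}\ \ (p>1),\qquad\|\mathcal D\|_{L^1}\lesssim\log(2+t),
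$$

$$
\|\mathcal E\|_{L^p}\lesssim T^{-\frac32}\|(1+r)^{-2}\|_{L^p(r\le T)}+T^{-\frac94+\frac5{2p}}.\tag{5.4}
$$

The right side of (5.4) is $o(t^{-2+5/(2p)})$ for $p<5$, and $o(t^{-\alpha_p})$ for $p<\infty$. Use Lemma 5.1 inside the zones and these bounds outside them. For the density only the first zone is needed, and the region $r\le R+3$ contributes $O(t^{-3/2})$. Let $t\to\infty$ and then $A\to\infty$. ∎

*Proof of Theorem 1.2(ii).* By (4.12), $t^{3/2}U\to U_\infty$ in each $H^1(\Omega_{R'})$. By (4.10) and Agmon's inequality, the convergence is uniform on $\Omega_{R'}$. Integrate (2.1) over $[t,t+1]$, multiply by $t^{3/2}$, and let $t\to\infty$. This gives $\mathcal AU_\infty=0$, and the momentum component vanishes on $\partial\Omega$. By (5.3), $U_\infty=(0,c_0J)+O(r^{-1})$. Uniqueness for (1.6) implies $U_\infty=(q,v)$. ∎

*Proof of Corollary 1.3.* The upper bounds follow from (1.5) and (5.4). The lower bounds for $u$, and for $\rho-1$ when $p\le5$, follow from Lemma 5.1. For $p\ge5$, use part (ii) and $q\not\equiv0$. ∎

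### 5.3 The echo along rays

*Proof of Theorem 1.2(iii).* Fix $\delta>0$ and let $\delta\le r/t\le1-\delta$. In this region $\mathcal E\asymp t^{-7/2}$ and $\mathcal H\lesssim t^{-9/2}$. In particular, $V^0_n$ is negligible.

*Step 1: the obstacle.* We have $g_\infty=(\operatorname{div}(\chi v),\ \nabla(\chi q)-L(\chi v))$. The divergence theorem gives $\int g_\infty=(0,-\mathbf F)$. By the second item before (4.13), $g-\varphi g_\infty$ contributes $o(t^{-7/2})$ to $Z_n$.

The main terms in Lemma 6.2(c) change by $O(t^{-9/2})$ under bounded translations. Therefore

$$
Z_n=-\frac{\mathbf F\cdot\hat x}{4\pi}\Big(\frac{\varphi'(d)}r+\frac{\varphi(d)}{r^2}\Big)+o(t^{-\frac72})=\frac{\mathbf F\cdot\hat x}{8\pi}\,\frac{5r-2t}{r^2d^{5/2}}+o(t^{-\frac72}).
$$

This is the profile in (1.8). It remains to show that $V^1_n=o(t^{-7/2})$.

*Step 2: reduction to an explicit source.* By (4.15) and the proof of (3.9), $V^1_n=\mathcal J[\chi Q]+O(t^{-4})$. Here $\mathcal J[Q]$ is the contribution of the far pieces. It is a linear combination of integrals

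$$
\int_0^t\!\!\int\partial_z^\alpha\mathsf k(z,\sigma)\,(1-\zeta_x(y))\,Q(y,s)\,dy\,ds,\qquad z=x-y,\quad\sigma=t-s,\quad|\alpha|\in\{1,2\},
$$

where $\mathsf k$ is an entry of the first row of $G^\flat$. In particular, $|\mathcal J[Q]|\lesssim K_1\star|Q|$.

Outside the zones $r\le A\ell$ and $d\le A\ell$, (1.5) gives $|Q|\lesssim A^{-1}S\omega$. Inside them, $Q$ is a quadratic form in $U$ up to $O(|U|^3)$, and Lemma 5.1 applies. Insert the two profiles into this quadratic form and cut them off smoothly. For every $\eta>0$ we obtain $A$, $s_0$, $\psi_1\in C_c^\infty(\mathbb R^3)$ and $\psi_2\in C_c^\infty(\mathbb R\times\mathbb S^2)$ such that

$$
|\chi Q-Q^{(1)}-Q^{(2)}|\le\eta\,S\omega\qquad\text{for }s\ge s_0,\ |y|\ge A,
$$

where

$$
Q^{(1)}=\mathbf 1_{s\ge s_0}\,s^{-3}\psi_1\Big(\frac y{\sqrt s}\Big),\qquad Q^{(2)}=\mathbf 1_{s\ge s_0}\,s^{-4}\psi_2\Big(\frac{s-|y|}{\sqrt s},\hat y\Big).
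$$

By Lemma 6.1, this error contributes at most $C\eta t^{-7/2}$, with $C$ independent of $\eta$.

The two excluded sets are negligible. On $s\le s_0$ the source is $O(\langle y\rangle^{-10})$, and on $|y|\le A$ it is $O((1+s)^{-3})$. Direct integration against $K_1$ gives $O(t^{-5})$ in both cases.

*Step 3: cancellation.* We show that $\mathcal J[Q^{(i)}]=O(t^{-4})$ for $i=1,2$. Insert a smooth cut-off in the variable $(|z|-\sigma)/(\delta t)$, supported in $[-\frac14,\frac14]$ and equal to $1$ on $[-\frac18,\frac18]$. By (3.4), the error is $O(e^{-c\sqrt t})$.

For large $t$ we have $s\asymp\sigma\asymp|z|\asymp t$ on the remaining support. For $i=1$, this follows from $|z|=r+O(\sqrt t)$. For $i=2$, it follows from

$$
\big||y|+|z|-t\big|\le\tfrac\delta4t+O(\sqrt t),\qquad\big||y|-|z|\big|\le r\le(1-\delta)t.
$$

For $i=2$ we also have $2|y||z|(1-\hat y\cdot\hat z)=(|y|+|z|)^2-r^2\gtrsim t^2$.

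Let $\mathcal T=\partial_s+\mathbf c\cdot\nabla_y$, with $\mathbf c=0$ for $i=1$ and $\mathbf c=\hat y$ for $i=2$. In both cases,

$$
1-\mathbf c\cdot\hat z\gtrsim1,\qquad|Q^{(i)}|+t\,|\mathcal TQ^{(i)}|\lesssim S\omega.
$$

By (3.4) and (3.5), $|\mathsf k|\lesssim t^{1/2}K_1$, $|\nabla^2\mathsf k|\lesssim t^{-1/2}K_1$, and

$$
\nabla_z\mathsf k=\frac{\hat z}{1-\mathbf c\cdot\hat z}\,\mathcal T\big[\mathsf k(x-y,t-s)\big]+O(t^{-\frac12}K_1).
$$

Integrate by parts along $\mathcal T$. There are no boundary terms. We have $\operatorname{div}\mathbf c=O(t^{-1})$, and a derivative of the cut-off, of the coefficient or of $Q^{(i)}$ also gains $t^{-1}$. Hence

$$
|\mathcal J[Q^{(i)}]|\lesssim t^{-1/2}K_1\star(S\omega)+e^{-c\sqrt t}\lesssim t^{-4}.
$$

Thus $\limsup t^{7/2}|V^1_n|\le C\eta$, uniformly in the region. Since $\eta$ is arbitrary, the proof is complete. ∎

## 6. Appendix: Analytic tools

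The first lemma refines the convolution estimates of [15, 16] inside the cone. Let

$$
S=S_1+S_2,\qquad S_1=\ell^{-2}(\ell+r)^{-4},\qquad S_2=\ell^{-4}(\ell+d)^{-4},
$$

and write $\ell_s=\sqrt{1+s}$.

**Lemma 6.1.** *For all $x\in\mathbb R^3$ and $t\ge0$,*

$$
K_1\star(S\omega)\lesssim\min\{T^{-\frac94},\ \mathcal H+\mathcal E\},\qquad K_2\star(S\omega)\lesssim\min\{\ell^{-\frac12}\mathcal D,\ (1+r)^{\frac25}T^{-\frac{11}5}\}.
$$

*Proof.* Put $K_1'=T^{-5/2}(1+d/\ell)^{-5}$ and $K_2'=(\ell+r)^{-4}$. The triangle inequality gives $\omega(x-y,t-s)\,\omega(y,s)\le\omega(x,t)$. Hence $K_j\star(S\omega)\le\omega\,(K_j'\star S)$.

We have $\|S\|_{L^1}\lesssim T^{-3/2}$, $\|S\|_{L^2}\lesssim T^{-9/4}$ and $\|K_j'\|_{L^2}\lesssim T^{-5/4}$. Use the $L^\infty$–$L^1$ bound for $s\le t/2$ and the Cauchy–Schwarz inequality for $s\ge t/2$. The second range contributes $O(T^{-9/4})$, and

$$
K_1'\star S\lesssim T^{-\frac94},\qquad K_2'\star S\lesssim T^{-2}.\tag{6.1}
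$$

**The kernel $K_2$.** Since $\int_0^\infty S(y,s)\,ds\lesssim\langle y\rangle^{-7/2}$ and $K_2'\le(1+r)^{-4}$, we also have $K_2'\star S\lesssim\langle x\rangle^{-7/2}$. With (6.1), this gives $K_2'\star S\lesssim(\ell+r)^{-7/2}$, which is the first bound.

For $s\le t/2$,

$$
K_2(x-y,t-s)\lesssim(1+r)^{2/5}\langle y\rangle^{2/5}T^{-11/5},\qquad\int\langle y\rangle^{2/5}S(y,s)\,dy\lesssim(1+s)^{-11/10}.
$$

This gives the second bound.

**The kernel $K_1$.** By (6.1), only the region $d=t-r\ge\ell$ remains. There $\mathcal E\asymp T(1+r)^{-2}d^{-5/2}\ge T^{-1}d^{-5/2}$.

On the set $||x-y|-(t-s)|\ge d/8$ we have $K_1\lesssim(1+d/\ell)^{-N}K_1'$. So this set contributes $O(\mathcal H)$.

On its complement, use polar coordinates about $x$, with radius $a=t-s+\tau\ell_{t-s}$. The contribution is at most

$$
C\int_{\mathbb R}\langle\tau\rangle^{-N-3}\int\bar S(a,s)\,ds\,d\tau,\qquad\bar S(a,s)=\frac1{2ra}\int_{|r-a|}^{r+a}b\,S(b,s)\,db.
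$$

Here $\bar S$ is the mean of $S(\cdot,s)$ over the sphere $|y-x|=a$. The inner integral is taken over those $s\in[0,t]$ for which

$$
a\ge0,\qquad|a-(t-s)|\le\min\{d/8,\ |\tau|\ell\}.
$$

It suffices to prove $\int\bar S\,ds\lesssim\langle\tau\rangle\mathcal E$.

For $S_1$ we have

$$
\bar S_1\lesssim\ell_s^{-2}(\ell_s+|r-a|)^{-2}(\ell_s+r+a)^{-2}.
$$

To see this, take the supremum over the sphere if $\ell_s+|r-a|\ge(r+a)/2$. Otherwise $ra\gtrsim(\ell_s+r+a)^2$, and we use the integral formula.

If $s\le d/2$, then $|r-a|\ge3d/8$. If $s\ge d/2$, then $\ell_s\gtrsim\sqrt d$ and $|r-a|\ge|s-d|-|\tau|\ell$. Thus

$$
\int\bar S_1\,ds\lesssim(1+r)^{-2}\big(d^{-2}\log(2+d)+|\tau|\ell d^{-2}+d^{-\frac32}\big)\lesssim\langle\tau\rangle\mathcal E.
$$

For $S_2$ there are four cases.

**Case 1: $s\le d/4$.** On the sphere, $|y|\ge s+3d/8\ge2s$. Hence $S_2\lesssim S_1$.

**Case 2: $s\ge t-d/4$.** On the sphere, $s-|y|\ge3d/8$. Hence $S_2\lesssim T^{-2}d^{-4}$, and the time integral is $O(T^{-2}d^{-3})$.

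**Case 3: $d/4\le s\le t-d/4$ and $r\ge t/2$.** Here $a\ge d/8$ and $\int_0^\infty bS_2\,db\lesssim\ell_s^{-5}$. Hence $\bar S_2\lesssim T^{-1}d^{-1}\ell_s^{-5}$, and the time integral is $O(T^{-1}d^{-5/2})$.

**Case 4: $d/4\le s\le t-d/4$ and $r\le t/2$.** Now $s\asymp a\asymp d\asymp T$. On the sphere, $||y|-s|\ge\delta_s:=(|t-2s|-r-|\tau|\ell)_+$. Using both the supremum and the integral formula, we get

$$
\bar S_2\lesssim T^{-4}(1+\delta_s/\ell)^{-2}\min\{1,\ell/r\}.
$$

Since $\int(1+\delta_s/\ell)^{-2}\,ds\lesssim r+\langle\tau\rangle\ell$, the time integral is $O(\langle\tau\rangle T^{-7/2})$.

Each of these bounds is $O(\langle\tau\rangle\mathcal E)$. ∎

The second lemma treats a source at a fixed point that is not in divergence form.

**Lemma 6.2.** *Let $r\ge1$ and $t\ge0$.*

*(a) For $p>1$,*
$$
\int_0^tr^{-2}\mathsf e(x,t-s)(1+s)^{-p}\,ds\lesssim\mathcal H+\mathbf 1_{t-r\ge\ell}\ r^{-\frac32}d^{-p}.
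$$

*(b) For every $\alpha$,*
$$
\int_0^t\mathbf 1_{r\le t-s}\,|\partial^\alpha\mathcal O(x,t-s)|\,\varphi(s)\,ds\lesssim\mathcal D.
$$

*(c) If $t-r\ge\ell$, then*
$$
\int_0^tG^\flat(x,t-s)\varphi(s)\,ds=\frac{a_1(0)\varphi'(d)}{4\pi r}+\frac{a_2(0)\varphi(d)}{4\pi r^2}+O\Big(\mathcal H+\frac{\sqrt r}d\,\mathcal E\Big).
$$

*Proof.* (a) If $r\ge t$, then $\mathsf e(x,t-s)\le\mathsf e(x,t)$, and (3.1) applies. If $0\le t-r\le\ell$, then $r^{-2}\lesssim\mathcal H$.

Let $t-r\ge\ell$. For $s\le d/2$ we have $\mathsf e(x,t-s)\le\mathsf e(x,t)^{1/2}$, and (3.1) applies again. For $s\ge d/2$, use $(1+s)^{-p}\lesssim d^{-p}$ and $\int\mathsf e(x,\sigma)\,d\sigma\lesssim\sqrt r$.

(b) The integral vanishes unless $r\le t$. By (3.2), the times $s\le t/2$ contribute $O((\ell+r)^{-3})$. The remaining times contribute at most

$$
CT^{-\frac32}\int_0^t(\sqrt\sigma+r)^{-3}\,d\sigma\lesssim T^{-\frac32}\min\{r^{-1},Tr^{-3}\}\lesssim(\ell+r)^{-3}.
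$$

(c) Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,\frac14]$ and $\zeta=1$ on $[\frac12,\infty)$. Put $\varphi_d(s)=\zeta(s/d)\varphi(s)$, extended by zero to $s<0$. As in (a), $\varphi-\varphi_d$ contributes $O(\mathcal H)$.

On all of $\mathbb R$ we have $|\varphi_d^{(j)}|\lesssim d^{-3/2-j}$. Since $h_1$ and $h_2$ vanish for $\sigma\le0$, an integration by parts gives

$$
\int_0^tG^\flat(x,t-s)\varphi_d(s)\,ds=\int_{\mathbb R}\Big(\frac{h_1(r,\sigma)}{4\pi r}\varphi_d'(t-\sigma)+\frac{h_2(r,\sigma)}{4\pi r^2}\varphi_d(t-\sigma)\Big)\,d\sigma.
$$

By Lemma 3.1, $\int h_i\,d\sigma=a_i(0)$ and $\int|\sigma-r||h_i|\,d\sigma\lesssim\sqrt r$. Replacing $t-\sigma$ by $d$ therefore gives the two main terms, with the error

$$
O\big(\sqrt r\,(r^{-1}d^{-\frac72}+r^{-2}d^{-\frac52})\big)=O\big(\sqrt r\,d^{-1}\mathcal E\big).\qquad∎
$$
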